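# Hecke fields of fixed level have unbounded local degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buzzard asked whether the eigenforms of a fixed level $N$ prime to $p$, in all weights, are defined over a single finite extension of $\mathbb Q_p$. We show that the answer is no, for every $p$ and every $N$. The residue degrees are unbounded in every $p$-adic neighbourhood of every newform on $\Gamma_0(N)$.

## 1. Introduction

Fix a prime $p$, an integer $N\ge1$ prime to $p$, and an embedding $\overline{\mathbb Q}\subset\mathbb C_p$. Normalize $v(p)=1$. All forms have trivial character and even weight $k\ge2$. Write $\mathbb Q_p(g)$ for the field generated by the Hecke eigenvalues of $g$.

Buzzard [Bu, Question 4.4] asked whether $[\mathbb Q_p(g):\mathbb Q_p]$ is bounded as $g$ runs over the eigenforms of level $N$ and all weights. The following was known.

* Calegari and Emerton state boundedness as a conjecture [CE, Conjecture 1.1]. As evidence they prove that residually congruent eigenforms are congruent, away from $p$, modulo a positive rational power of $p$ independent of the weights.
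* Kiming, Rustom and Wiese [KRW] relate boundedness to the finiteness of eigenforms modulo $p^m$. They note that even the boundedness of residue degrees is open.
* For $p=2$ and $N=1$, Buzzard suggested the bound $2$. Martin and Medvedovsky found examples exceeding it, as reported in [LW, §1].
* Liu, Truong, Xiao and Zhao [LTXZ] determine the valuations of $U_p$-eigenvalues for $p\ge11$ and irreducible residual representations that are reducible and very generic at $p$.

To my knowledge, the question had not been decided for any pair $(N,p)$. We decide it for all of them.

**Theorem 1.** *Let $f$ be a newform on $\Gamma_0(N)$ and let $\eta>0$. Let $\mathcal F$ be the set of newforms $g$ on $\Gamma_0(N)$, of any weight, such that $|a_\ell(g)-a_\ell(f)|<\eta$ for all primes $\ell\nmid Np$.*

1. *For every $t$, there is $g\in\mathcal F$ with $\zeta_{2^t}+\zeta_{2^t}^{-1}\in\mathbb Q_p(a_p(g))$.*
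2. *The residue degrees of the fields $\mathbb Q_p(a_p(g))$, $g\in\mathcal F$, are unbounded.*
3. *If $p=2$ or $p\equiv1\pmod4$, their ramification indices are also unbounded.*

We make no claim about ramification indices when $p\equiv3\pmod 4$.

Fix an auxiliary prime $q\nmid N$ with $q\equiv-1\pmod{24p}$, and put $N'=Nq$. For newforms of level dividing $N'$, set
$$d(g,g')=\sup_{\ell\nmid N'p}|a_\ell(g)-a_\ell(g')|.$$
A *root* of a newform $g$ of weight $k$ is a root $\alpha$ of $X^2-a_p(g)X+p^{k-1}$. Call it *small* if $0<v(\alpha)<(k-2)/2$. A small root lies in $\mathbb Q_p(a_p(g))$, because the two roots have different valuations. Theorem 1 follows by iterating the next result.

**Theorem 2.** *Let $g$ be a newform of level dividing $N'$, with a root $\alpha$ of positive valuation. Suppose that $\mu\in\mathbb C_p^\times$ satisfies*
$$\theta:=\alpha(\mu-\mu^{-1})\in\mathbb Q_p^\times,\qquad \mu^2\ne-1.$$
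*For every $\eta>0$ there are a newform $g'$ of level dividing $N'$, a small root $\alpha'$ of $g'$, and an integer $\kappa$, such that $d(g,g')<\eta$ and $|p^{-\kappa}\alpha'-\mu|<\eta$.*

**Method and credit.** Lang and Wake [LW] determine Hecke fields in weight $2$ and prime-square level. They obtain a divisibility between a global polynomial and an explicit local one, and force equality by comparing the valuations of the constant terms [LW, §5]. The Hecke fields are then read off from the local model.

Our argument has a similar step at $p$, with the weight as variable and a matrix for $U_p$ in place of a deformation ring. An explicit local polynomial divides a truncated determinant of $U_p$. Comparing constant terms shows that the quotient has no zeros near the origin (Lemma 5). This controls $U_p$ well enough to produce the quadratic relation in Theorem 2.

The local polynomial is modelled on the ghost series of Bergdall and Pollack [BP]. The corank argument giving its zeros comes from [LTXZ], and (7) below is a version of the halo estimate of [LWX]. We prove what we need of these and do not use the ghost conjecture.

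## 2. Theorem 2 implies Theorem 1

**The level.** We claim that a newform $g$ of level dividing $N'$ has level exactly $N$ once $d(f,g)$ is small enough. By Chebotarev, $d(f,g)$ is the uniform distance between the traces of $\rho_f$ and $\rho_g$. Consider a sequence with $d(f,g)\to0$. Since $\rho_f$ is irreducible, after conjugation $\rho_g\to\rho_f$ uniformly [BCKL]. We use local–global compatibility away from $p$ [Ca].

If $q$ divides the level of $g$, then a Frobenius lift at $q$ has $\mathrm{tr}^2/\det=(q+1)^2/q$ under $\rho_g$. Deligne's bound excludes this value for $f$, so this happens only finitely often.

At a prime dividing $N$, the restrictions of $\rho_g$ and $\rho_f$ to wild inertia are eventually isomorphic. The dimension of the inertia invariants can only increase in the limit. Hence the conductor $N$ of $\rho_f$ eventually divides that of $\rho_g$, which proves the claim. Shrink $\eta$ accordingly.

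**The iteration.** Let $\Sigma$ be the closure in $\mathbb C_p^\times$ of the numbers $p^a\alpha$, where $a\in\mathbb Z$ and $\alpha$ is a small root of some $g\in\mathcal F$. By Krasner's lemma, each element of $\Sigma\cap\overline{\mathbb Q}_p$ lies in $\mathbb Q_p(a_p(g))$ for some $g\in\mathcal F$.

The form $f$ has a root of positive valuation. Apply Theorem 2 to it and let $\theta\to0$. This gives $1\in\Sigma$. Theorem 2 and continuity of roots also give
$$\xi\in\Sigma,\quad \xi(\mu-\mu^{-1})\in\mathbb Q_p^\times,\quad\mu^2\neq-1\quad\Longrightarrow\quad\mu\in\Sigma.\tag{1}$$

Put $\xi(x)=\sqrt{-1}\,(1-x)/(1+x)$. Then $\xi(x)^2\ne-1$ for $x\neq0$, and
$$\xi(\sqrt{-1})=1,\qquad \xi(x^2)\bigl(\xi(x)-\xi(x)^{-1}\bigr)=-2,\qquad x+x^{-1}=2\,\frac{1-\xi(x)^2}{1+\xi(x)^2}.$$
By (1) and induction, $\xi(\zeta_{2^t})\in\Sigma$ for $t\ge2$. This proves part 1. It also proves part 2 for odd $p$ and part 3 for $p=2$.

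If $p\equiv1\pmod4$, then $\xi(p)\in\mathbb Q_p^\times$. Starting from $1\in\Sigma$, we get $\xi(p^{1/2^t})\in\Sigma$ for all $t\geq 1$. This proves part 3.

Finally let $p=2$, and let $\overline\Sigma\subset\overline{\mathbb F}_2^\times$ be the set of residues of units in $\Sigma\cap\overline{\mathbb Q}_2$. For each $\bar\xi\in\overline\Sigma$, the equation $\bar\mu+\bar\mu^{-1}=\bar\xi^{-1}$ has two distinct solutions. Both lie in $\overline\Sigma$ by (1), and different $\bar\xi$ give disjoint pairs. So the nonempty set $\overline\Sigma$ is infinite. This proves part 2. ∎

## 3. A matrix model for $U_p$

### 3.1. A free module

Put
$$\Gamma=\mathrm{PSL}_2(\mathbb Z),\quad \Gamma_0=\Gamma_0(p)/\{\pm1\},\quad w=\begin{pmatrix}0&-1\\p&0\end{pmatrix},\quad\Gamma^+=\Gamma_0\sqcup w\Gamma_0.$$
Let $G$ be the image of $\mathrm{GL}_2^+(\mathbb Z[1/p])$ in $\mathrm{PGL}_2(\mathbb Q)$. Its action on the Bruhat–Tits tree gives $G=\Gamma*_{\Gamma_0}\Gamma^+$ [Se2].

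The $\Gamma$-set $X=\Gamma\sqcup\Gamma$ is isomorphic, as a $\Gamma_0$-set, to $p+1$ copies of $\Gamma^+$. So $G$ acts on $X$, with both $\Gamma$ and $\Gamma^+$ acting freely with finitely many orbits. Put $\mathcal B=\mathbb P^1(\mathbb Z/N')$, and define a $G$-module $L$ by
$$0\to L\to\mathbb Z[X\times\mathcal B]\to\mathbb Z[\mathcal B]\to0.\tag{2}$$

*The module $L$ is finite free over both $\mathbb Z[\Gamma]$ and $\mathbb Z[\Gamma^+]$.* Indeed, both groups act transitively on $\mathcal B$. An element of prime order in either group has a lift with characteristic polynomial $x^2+1$, $x^2+x+1$ or $x^2+p$. These are irreducible modulo $q$. So the point stabilizers are torsion-free non-cocompact lattices, hence free groups of finite rank.

Over such a stabilizer, $\ker(\mathbb Z[X]\to\mathbb Z)$ is the sum of the augmentation ideal and a finite free module, so it is finite free. The module $L$ is induced from it.

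Let $h$ be the rank of $L$ over $\mathbb Z[\Gamma]$, and put $s=(p+1)h$. Fix a $\mathbb Z[\Gamma_0]$-basis of $L$ consisting of $s/2$ pairs interchanged by $w$.

### 3.2. The Banach space

Let $\mathcal A=\mathbb C_p\langle p^{1/2}z\rangle$. Nonsingular integer matrices with $p\mid c$ and $p\nmid d$ act on it, with norm at most $1$, by
$$\Bigl(\phi\Big|_k\begin{pmatrix}a&b\\c&d\end{pmatrix}\Bigr)(z)=(cz+d)^{k-2}\phi\Bigl(\frac{az+b}{cz+d}\Bigr).$$
In every weight, identify $\mathcal A\otimes_{\Gamma_0}L$ with $S=\mathcal A^s$. This space has an orthonormal basis with $s$ vectors $p^{i/2}z^i$ in each *degree* $i\ge0$. We index matrix entries by their degrees, suppressing the index in $\{1,\dots,s\}$. Let $S_{<r}$ be the span of the degrees below $r$.

Tensoring (2) gives a map $\partial_k:S\to\mathcal A\otimes_{\Gamma_0}\mathbb Z[X\times\mathcal B]$. By Shapiro's lemma,
$$H_k:=\ker\partial_k=H_1(\Gamma_0(N'p),\mathcal A),\qquad H_k\cap S_{<k-1}=H_1(\Gamma_0(N'p),\mathrm{Sym}^{k-2}).$$

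We use two standard facts (see [AS]). First, the commuting Hecke operators on $H_k$ are induced by chain maps. These are matrices whose entries are integer combinations of operators $|_k\gamma$, with the combinations independent of $k$. Second, by Eichler–Shimura, the eigensystems of $U_p$ and the $T_\ell$ ($\ell\nmid N'p$) on $H_k\cap S_{<k-1}$ are those of $M_k(\Gamma_0(N'p))$.

For $U_p$ we use the chain map
$$U_k(\phi\otimes x)=\sum_{a=0}^{p-1}\phi|_k\beta_a\otimes\beta_a^{-1}x,\qquad\beta_a=\begin{pmatrix}p&a\\0&1\end{pmatrix}.$$
In the monomial basis its matrix is $(p^iV_{ii'})$. Here $V_{ii'}$ is the coefficient of $y^i$ in an integer combination of series
$$(cy+d)^{k-2}\Bigl(\frac{ay+b}{cy+d}\Bigr)^{i'},\qquad a,b,c,d\in\mathbb Z,\quad p\nmid d.\tag{3}$$
The combination is independent of $k,i,i'$. In particular $V_{ii'}\in\mathbb Z_p$. In the orthonormal basis,
$$U_k=\bigl(p^{(i+i')/2}V_{ii'}\bigr).\tag{4}$$

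Thus $U_k$ is compact. It preserves $S_{<k-1}$ and has norm at most $|p|^{k-1}$ on the quotient. Eisenstein series have slope $0$ or $k-1$, and $p$-new cusp forms have slope $(k-2)/2$. We obtain:

**Classicality.** *A simultaneous eigenvector in $H_k$, with $U_k$-eigenvalue $\alpha$ satisfying $0<v(\alpha)<(k-2)/2$, comes from a newform of level dividing $N'$ with small root $\alpha$.*

### 3.3. The Atkin–Lehner relation

Put $r=k-1$. On $S_{<r}$ define
$$W(\phi\otimes x)=\phi|_kw\otimes w^{-1}x,\qquad \mathrm{Tr}(\phi\otimes x)=\sum_{\gamma\in\Gamma/\Gamma_0}\phi|_k\gamma\otimes\gamma^{-1}x.$$
The matrices $\beta_aw^{-1}$ represent the nontrivial cosets in $\Gamma/\Gamma_0$. Hence $U_k=W(\mathrm{Tr}-1)$.

Since $z^i|_kw=(-1)^i(pz)^{r-1-i}$, the matrix of $W$ in the monomial basis is $\mathrm{diag}(p^i)J_r$. Here $J_r$ is a signed permutation matrix that interchanges degrees $i$ and $r-1-i$, and $J_r^2=1$. Therefore
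$$V=J_r(\mathrm{Tr}-1)\quad\text{on the columns of degree }<r.\tag{5}$$

In the monomial basis, $\mathrm{Tr}$ is an integer matrix. It is the projection to $\mathrm{Sym}^{k-2}\otimes_\Gamma L$ followed by the transfer. So it has rank $hr$ and satisfies $\mathrm{Tr}^2=(p+1)\mathrm{Tr}$. It follows that
$$\det(\mathrm{Tr}-1)=\pm p^{hr},\qquad(\mathrm{Tr}-1)^{-1}=p^{-1}\mathrm{Tr}-1.\tag{6}$$

### 3.4. An approximation lemma

We recall Riesz theory [Se1]. For compact $U$, the resolvent $(1-YU)^{-1}$ is meromorphic in $Y$. Take a circle $|Y-Y_0|=\tau<|Y_0|$ containing no pole. Write $\mathrm{Res}$ for the coefficient of $(Y-Y_0)^{-1}$ in a Laurent expansion on this circle. Then
$$e=-\mathrm{Res}\;Y^{-1}(1-YU)^{-1}$$
is the *Riesz projector* onto the generalized eigenspaces whose reciprocal eigenvalues lie inside the circle. It has finite rank and is a norm limit of polynomials in $U$.

**Lemma 3.** *Each weight $k_0$ lies in a $p$-adic ball $\mathcal U$ with the following property. Let $k,k'\equiv k_0\pmod{p(p-1)}$ run through sequences of weights in $\mathcal U$ with $k-k'\to0$ $p$-adically. Let $x\in H_k$ be unit vectors with $T_\ell x=a_\ell x$ for all $\ell\nmid N'p$. Let $e$ be Riesz projectors of $U_{k'}$, of bounded norm and rank, with $\|ex\|$ bounded away from $0$.*

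*Then eventually $eH_{k'}$ contains a simultaneous eigenvector whose $T_\ell$-eigenvalues are $a_\ell+o(1)$, uniformly in $\ell$.*

*Proof.* We first show that $\partial_{k_0}$ is onto. Its cokernel is the space of $\Gamma_0(N'p)$-coinvariants of $\mathcal A$. Put
$$t=N'p^3,\qquad D_+=d/dz,\qquad D_-=(k_0-2)z-z^2\,d/dz.$$
The two unipotent matrices with off-diagonal entry $t$ act as $\exp(tD_\pm)$. Since $\|tD_\pm\|\le p^{-5/2}$, the operator $\exp(tD_\pm)-1$ has the same image as $D_\pm$. Now $D_+z=1$, and $D_+z^{i+1}+D_-z^{i-1}=k_0z^i$ for $i\ge1$. So the two images together span $\mathcal A$.

As $k-k'\to0$, we have $(cz+d)^{k-k'}\to1$ uniformly in $c,d$. Hence $\partial_k$, $U_k$ and the chain maps $T_\ell$ are uniformly norm-continuous in the weight, uniformly in $\ell$. By the open mapping theorem, for $k'$ near $k_0$ the maps $\partial_{k'}$ are onto, with a uniform bound on preimages. So there is $x'\in H_{k'}$ with $x'-x=o(1)$.

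The vector $y=ex'$ has norm bounded away from $0$. It satisfies $(T_\ell-a_\ell)y=e(T_\ell-a_\ell)x'=o(1)$, uniformly in $\ell$.

Suppose that every eigensystem on $eH_{k'}$ differs from $(a_\ell)$ by at least a fixed $\eta>0$ at some $\ell$. The residue field of $\mathbb C_p$ is infinite. So some integral linear combination $\Theta$ of the $T_\ell-a_\ell$ has all its eigenvalues on $eH_{k'}$ of absolute value at least $\eta$. Since $\|\Theta\|\le1$, Cayley–Hamilton gives
$$\eta^{\dim eH_{k'}}\|y\|\le\|\Theta y\|=o(1).$$
The dimension is bounded, so this is eventually impossible. ∎

## 4. Comparing two weights

Fix a weight $k_0$, and $\nu\in\mathbb Z_{(p)}\setminus\mathbb Z$ with $\nu\equiv k_0-1\pmod p$. Let $M$ be a large integer and put $j_0=(p-1)p^M$. Choose an integer $n$ with
$$\tfrac23j_0\le n\le\tfrac34j_0,\qquad n\equiv k_0-1\pmod{p-1},\qquad n\equiv\nu\pmod{p^{\lfloor M/2\rfloor}}.$$
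Then $n$ is odd. Constants $C$ and $O(\cdot)$ are independent of $M$ and of all matrix indices. Limits are taken as $M\to\infty$.

**Lemma 4.** *For $\delta\ge1$, we have $\sum_{j\ge1,\,|j-n|\le\delta}v(j)\le C\delta$.*

*Proof.* Write $j=n+i$. Since $\nu$ is rational but not an integer, $v(\nu+i)\le C\log(2+|i|)$. Either $v(j)=v(\nu+i)$, or $v(\nu+i)\ge\lfloor M/2\rfloor$. In the second case $M=O(\delta)$, and $v(j)\le\log_p(n+\delta)=O(\delta)$. So every term is $O(\delta)$. The sum of the valuations of $t$ consecutive positive integers is at most $t$ plus the largest of them. ∎

Define
$$Z=\{j\in p(p-1)\mathbb Z: n/p<j<pn\}.$$
Then $j_0\in Z$ and $n\notin Z$. Since $pn<(p-1)p^{M+1}$, every $j\in Z$ has $v(j)\le M$, and $j_0$ is the only element with $v(j-j_0)>M$.

In (3), replace $(cy+d)^{k-2}$ by $(cy+d)^{n-1}\langle d\rangle^u(1+cy/d)^u$. Here $\langle d\rangle\in1+2p\mathbb Z_p$ is $d$ divided by a root of unity. This gives a matrix $V(u)$ over $\mathbb Q_p\langle u\rangle$. It is the matrix $V$ of weight $n+1+u$ whenever $u\in p(p-1)\mathbb Z_{\ge0}$. Let $A(u)$ be its $sn\times sn$ corner in degrees below $n$.

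For $\rho\ge0$, put $v_\rho(\sum c_tu^t)=\min_t(v(c_t)+t\rho)$. For a power series this is concave in $\rho$. It extends to a valuation on the fraction field.

### 4.1. Two bounds on minors

**Size.** Let $\omega(t)$ be the sum of $v(\lfloor i/p\rfloor!)$ over the degrees $i$ of the first $t$ basis vectors. A $t\times t$ minor $\Delta$ of $V(u)$, with row degrees $i_1,\dots,i_t$, satisfies
$$v_0(\Delta)\ge\omega(t)-\sum_a v(i_a!).\tag{7}$$

To prove this, consider the ring $\mathcal D$ of series $\sum c_iy^i/i!$ with $c_i\in\mathbb Z_p\langle u\rangle$. It contains $\mathbb Z_p[[y]]$, $\langle d\rangle^u$ and $(1+cy/d)^u$. For $\chi=(ay+b)/(cy+d)$, we have $\chi^p-\chi\in(p,y)\mathbb Z_p[[y]]$. The binomial theorem then gives $(\chi^p-\chi)^l/l!\in\mathcal D$ for all $l$.

Replace the source monomials $z^{i'}$ by the monic polynomials $(z^p-z)^{\lfloor i'/p\rfloor}z^{i'-p\lfloor i'/p\rfloor}$. The entries of the resulting matrix have $v_0\ge v(\lfloor i'/p\rfloor!)-v(i!)$. The change of basis is invertible over $\mathbb Z$, so Cauchy–Binet gives (7).

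**Vanishing.** Let $j\in Z$, and suppose that all columns of the minor have degree below $n+j$. Let $\#$ be the number of nonzero entries of $J_{n+j}$ in the corresponding submatrix. By (5), the submatrix of $V(j)$ has rank at most $h(n+j)+\#$. The order of vanishing of a determinant is at least the corank, so
$$\mathrm{ord}_{u=j}\,\Delta\ge t-h(n+j)-\#.\tag{8}$$
For the corner $A$, we have $\#=s(n-j)_+$, where $x_+=\max(x,0)$. Thus $A(j)$ has corank at least $hm(j)$, where
$$m(j)=\min(pn-j,\ pj-n).$$

### 4.2. The numerical criterion

Put
$$\Psi(u)=\prod_{j\in Z}(u-j)^{hm(j)},\qquad\sigma=s\sum_{i<n}\lfloor i/p\rfloor.$$

**Lemma 5.** *We have $\det A=p^{-\sigma}\Psi R$, with $R\in\mathbb Z_p\langle u\rangle$ and $v(R(0))=O(1)$.*

*Proof.* The corank bound shows that $\Psi$ divides $\det A$. Since $v(i!)=\lfloor i/p\rfloor+v(\lfloor i/p\rfloor!)$, (7) gives $v_0(\det A)\ge-\sigma$. Hence $R$ is integral. By (5) and (6), $v(\det A(0))=hn$. Therefore
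$$\frac{v(R(0))}{h}=\frac{(p+1)n^2}{2p}-\frac{(p-1)n}{2}+O(1)-\sum_{j\in Z}m(j)v(j).\tag{9}$$

For real $x>0$, define the following sums over positive multiples $j$ of $p-1$:
$$\Phi_0(x)=\sum_j(x-j)_+=\frac{x^2}{2(p-1)}-\frac x2+O(1),\qquad\Phi_1(x)=\sum_j(x-j)_+\,v(j).$$
Substituting $j=pj'$ gives $\Phi_1(px)=p\Phi_1(x)+p\Phi_0(x)$. The function
$$(pn-j)_+-(p+1)(n-j)_++(n-pj)_+$$
equals $m(j)$ on $(n/p,pn)$ and vanishes elsewhere. Integers prime to $p$ contribute nothing to $\Phi_1$. Consequently
$$\begin{aligned}\sum_{j\in Z}m(j)v(j)&=\Phi_1(pn)-(p+1)\Phi_1(n)+p\Phi_1(n/p)\\&=p\Phi_0(n)-p\Phi_0(n/p)\\&=\frac{(p+1)n^2}{2p}-\frac{(p-1)n}2+O(1).\end{aligned}$$
Substitute this into (9). ∎

In particular, for large $M$ the function $R$ has constant valuation on the disc $v(u)\ge M$.

### 4.3. The pivot transform

Let $P_-$ and $P_+$ be the projections onto degrees $<n$ and $\ge n$. For a matrix with invertible upper left block, its *principal pivot transform* is
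$$\mathrm{piv}\begin{pmatrix}A&B\\B'&D\end{pmatrix}=\begin{pmatrix}A^{-1}&-A^{-1}B\\B'A^{-1}&D-B'A^{-1}B\end{pmatrix}.$$
By Cramer's rule, its $(i,i')$ entry is $\pm\Delta/\det A$, for a minor $\Delta$ obtained from $A$ by two changes:

* delete column $i$ if $i<n$, and otherwise add row $i$;
* delete row $i'$ if $i'<n$, and otherwise add column $i'$.

Each change involves a single basis vector. The minor has size $sn+\epsilon$, with $\epsilon\in\{-1,0,1\}$. For such an entry, write
$$\delta=1+\max(|i-n|,|i'-n|).$$

Define
$$\gamma(u)=\prod_{j\in Z,\ j>n}(u-j)\Big/\prod_{j\in Z,\ j<n}(u-j),\qquad\lambda(u)=\gamma(u)/\gamma(0).$$
Then $v_\rho(\lambda)=0$ for $\rho\ge M$. Substituting $j=pj'$ in the numerator shows that $v(\gamma(0))$ is the number of multiples of $p-1$ in $(n/p,n)$. So $v(\gamma(0))=n/p+O(1)$.

**Lemma 6.** *Let $\Pi(u)=\mathrm{piv}(\lambda(u)^{-1}V(u))$.*

1. *For fixed $\delta$, the entry $\Pi_{ii'}$ is analytic and bounded on a disc about $0$, with radius and bound independent of $M$.*
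2. *Every entry satisfies $v_M(\Pi_{ii'})\ge-C-C\delta/M$.*

*Proof.* We have $\Pi_{ii'}=\pm\lambda^{-\epsilon}\Delta/\det A$. Put
$$Z_\delta=\{j\in Z:|j-n|\le p^2\delta\},\qquad Q=R\prod_{j\in Z_\delta}(u-j)^2.$$
We claim that $Q\Pi_{ii'}\in\mathbb Q_p\langle u\rangle$. Poles can occur only at points $j\in Z$.

Passing from $A(j)$ to the submatrix defining $\Delta$ lowers the corank by at most one. This settles $j\in Z_\delta$.

If $j\in Z\setminus Z_\delta$, then $\delta<n/p<j$, so (8) applies. For $j>n$ we have $\#=0$, and (8) gives order at least $hm(j)+\epsilon$. For $j<n$, the matrix $J_{n+j}$ pairs each changed index with an unchanged index of $A$, of degree below $n-\delta$. Thus $\#=s(n-j)+2\epsilon$, and the order is at least $hm(j)-\epsilon$. In both cases the lower bound is the order of $\Psi\lambda^\epsilon$ at $j$. The claim follows.

By (7) and Lemma 4,
$$v_0(\Delta)\ge-\sigma+\epsilon\bigl(v(\lfloor n/p\rfloor!)-v(n!)\bigr)-C\delta=-\sigma-\epsilon\lfloor n/p\rfloor-C\delta.$$
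Since $v_0(\lambda)=-n/p+O(1)$, this gives $v_0(Q\Pi_{ii'})\ge-C\delta$. The series $Q$ is integral, and $v(Q(0))\le C\delta$ by Lemmas 4 and 5. Part 1 follows.

For part 2, the formula $\binom ui=\frac ui\prod_{1\le l<i}(u/l-1)$ gives
$$v_M(V_{ii'})\ge-i/p^M,\qquad v_{M+2}\bigl(A-A(0)\bigr)\ge2.\tag{10}$$
By (6), $pA(0)^{-1}$ is integral. Hence $v_{M+2}(A^{-1})\ge-1$, and so $v_{M+2}(\Pi_{ii'})\ge-C-\delta/M$.

The power series $\psi=Q\Pi_{ii'}/Q(0)$ satisfies $v_0(\psi)\ge-C\delta$. It also satisfies $v_\rho(\psi)=v_\rho(\Pi_{ii'})$ for $\rho\ge M$. Concavity now gives
$$v_M(\psi)\ge\frac2{M+2}\,v_0(\psi)+\frac M{M+2}\,v_{M+2}(\psi)\ge-C-C\delta/M.\qquad∎$$

### 4.4. The comparison

Put $\kappa=(n+j_0-1)/2\in\mathbb Z$. For large $M$,
$$n/7\le\kappa-n\le j_0/6.$$
Let $J$ be the matrix $J_{2\kappa+1}$, extended by zero. We also write $J$ for the operator on $S$ with this matrix in the orthonormal basis.

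**Proposition 7.** *Fix $\theta\in\mathbb Q_p^\times$. There are weights $k'\equiv n+1\pmod{j_0}$ with $k'/\kappa\to\infty$, and scalars $\theta'\to\theta$, such that the operators*
$$K=\mathrm{piv}(p^{-n}U_{n+1}),\qquad\widehat K=\mathrm{piv}\bigl(\theta'^{-1}(p^{-\kappa}U_{k'}+J)\bigr)$$
*are defined and satisfy $\|K-\widehat K\|\to0$. Their entries in the orthonormal basis have valuation at least $\delta/4-C$.*

*Proof.* Write $\lambda=(1-u/j_0)\lambda_1$. The properties of $Z$ show that $\lambda_1(j_0)\in\mathbb Z_p^\times$. Choose positive integers $b$ with
$$-b\,\lambda_1(j_0)\,p^{n-\kappa}\to\theta.$$
Then $v(b)=\kappa-n+O(1)$. Set
$$u'=j_0(1+b),\qquad k'=n+1+u',\qquad\theta'=p^{n-\kappa}\lambda(u').$$
We have $\lambda_1(u')\equiv\lambda_1(j_0)\pmod{b\mathbb Z_p}$, so $\theta'\to\theta$. Also $k'/\kappa\to\infty$, because $b\ge p^{v(b)}$.

Put $\widehat\Pi=\mathrm{piv}(\lambda^{-1}(V+J))$. The corner of $V+J$ is still $A$, and $A(u')$ is invertible by Lemma 5. By (4),
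$$K_{ii'}=p^{(|i-n|+|i'-n|)/2}\,\Pi_{ii'}(0),\qquad\widehat K_{ii'}=p^{(|i-n|+|i'-n|)/2}\,\widehat\Pi_{ii'}(u').\tag{11}$$
The bound for $K$ follows from $v(\Pi_{ii'}(0))\ge-1$.

If $\delta\le\kappa-n$, then $J$ does not meet the relevant minor, so $\widehat\Pi_{ii'}=\Pi_{ii'}$. Otherwise $\delta\ge n/7$. Lemma 6 gives $v_M(A^{-1})\ge-Cn/M$, and we combine this with (10) in the formula for the pivot. In both cases,
$$v_M(\widehat\Pi_{ii'})\ge-C-C\delta/M.\tag{12}$$

On the open disc $v(u-j_0)>M$, the only possible pole of $\widehat\Pi_{ii'}$ is $j_0$. There $\lambda^\epsilon\det A$ has order exactly $hm(j_0)+\epsilon$. By (5), the columns of $V(j_0)+J$ of degree at most $2\kappa$ span a space of dimension $h(n+j_0)$. So a minor of size $sn+\epsilon$ using only those columns has order at least $hm(j_0)+\epsilon$. One further column lowers this bound by at most one.

Hence $\widehat\Pi_{ii'}$ has no pole on this disc if $i'\le2\kappa$, and at most a simple pole otherwise. Apply the maximum principle and (12) to $\widehat\Pi_{ii'}$ in the first case, and to $(1-u/j_0)\widehat\Pi_{ii'}$ in the second. In the second case $\delta>j_0$, so the loss at $u'$ is $v(b)\le\delta/6+C$. Thus
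$$v(\widehat K_{ii'})\ge\frac{\delta-1}2-\frac\delta6-\frac{C\delta}M-C,$$
which gives the required bound for large $M$.

For fixed $\delta$, we eventually have $\widehat\Pi_{ii'}=\Pi_{ii'}$. Since $u'\to0$, Lemma 6(1) and (11) give $\widehat K_{ii'}-K_{ii'}\to0$. The uniform decay of the entries turns this into norm convergence. ∎

## 5. Proof of Theorem 2

For an operator $K$, put
$$E(K)=P_++P_-K,\qquad F(K)=P_-+P_+K.$$
If $K=\mathrm{piv}(U)$, block multiplication shows that $E(K)$ is invertible and $U\,E(K)=F(K)$.

### Step 1. Choices

The number $Y_0=1/\mu$ is a simple root of $1-Y^2-\theta Y/\alpha$, whose other root is $-\mu$. Choose a closed disc $|Y-Y_0|\le\tau_0$ that avoids $0,\pm1,-\mu$ and on which $|Y^{-1}-\mu|<\eta$.

For $\alpha_1$ close enough to $\alpha$, we have $|\alpha_1|=|\alpha|$, and the polynomial
$$\varphi(Y)=1-Y^2-\theta Y/\alpha_1$$
has one root $Y_1$ with $|Y_1-Y_0|<\tau_0/2$ and one root outside the disc.

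Let $k_0$ be the weight of $g$. As $k\to k_0$ $p$-adically with $k\equiv k_0\pmod{p(p-1)}$, we have $U_k\to U_{k_0}$ in norm. So the Riesz projectors for a small circle about $1/\alpha$ converge. By Lemma 3 and classicality, every large such $k$ close enough to $k_0$ carries a newform $g_1$ of level dividing $N'$, with $d(g,g_1)<\eta$ and a root $\alpha_1$ as above.

Choose $\nu$ in §4 so close to $k_0-1$ that this applies to $k=n+1$, and that $n+1\in\mathcal U$, for all large $M$. The *other* root of $g_1$ is $p^n/\alpha_1$. It gives a unit vector $x\in H_{n+1}\cap S_{<n}$ with
$$p^{-n}U_{n+1}\,x=\alpha_1^{-1}x,\qquad T_\ell x=a_\ell(g_1)x.$$

Take $k',\theta',K,\widehat K$ from Proposition 7. Then $Kx=\alpha_1x$. Put $U'=p^{-\kappa}U_{k'}$ and
$$\mathcal P(Y):=(1-YU')E(\widehat K)=(1+YJ)E(\widehat K)-\theta'YF(\widehat K).\tag{13}$$

### Step 2. A good circle

Reindex the degrees by $i-n\in\mathbb Z$, and extend $K$ by zero to $c_0(\mathbb Z)^s$. Its entries lie in the locally compact field $\mathbb Q_p(\sqrt p)$ and decay uniformly. After passing to a subsequence, $K$ converges in norm to a compact operator $K_\infty$. So does $\widehat K$.

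Since $U_{n+1}$ preserves $S_{<n}$, we have $P_+K_\infty P_-=0$. Put $T=\theta Y/(1-Y^2)$. The operator $E(K_\infty)-TF(K_\infty)$ is block triangular, with diagonal blocks
$$P_-K_\infty P_--T\qquad\text{and}\qquad1-TP_+K_\infty P_+.$$
By Riesz theory, its inverse is meromorphic on $|Y-Y_0|\le\tau_0$, with finitely many poles. Fix a circle $\Omega=\{|Y-Y_0|=\tau\}$ containing none of them, with $\tau\in p^{\mathbb Q}$ and $\tau_0/2<\tau<\tau_0$. Norms of functions of $Y$ now mean supremum norms on $\Omega$.

### Step 3. A Riesz projector of bounded norm and rank

Let $\mathcal W$ be the span of the degrees $|i-n|\le t$. Let $K^\circ$ be the truncation of $K_\infty$ to $\mathcal W$, and write $E^\circ=E(K^\circ)$, $F^\circ=F(K^\circ)$.

For large $t$, the operator $E^\circ-TF^\circ$ has an analytic inverse on $\Omega$, bounded independently of $t$. It preserves $\mathcal W$, and it multiplies every other basis vector by $-T$ or by $1$. For $M$ large in terms of $t$, we have $\mathcal W\subset S_{<\kappa}$.

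Consider the operator $\mathcal P^\circ=(1+YJ)E^\circ-\theta YF^\circ$ on $S$. Split vectors into four components, in degrees $i<\kappa$, $i=\kappa$, $\kappa<i\le2\kappa$ and $i>2\kappa$. Then $\mathcal P^\circ a=y$ has the unique solution
$$\begin{aligned}a_1&=(1-Y^2)^{-1}(E^\circ-TF^\circ)^{-1}(y_1-YJy_3),\\a_2&=(1-Y^2)^{-1}(1-YJ)y_2,\\a_3&=y_3-YJE^\circ a_1,\\a_4&=y_4.\end{aligned}$$
So $(\mathcal P^\circ)^{-1}$ is bounded on $\Omega$, independently of $t$ and $M$. Modulo $\mathcal W+J\mathcal W$, these expressions are analytic on the whole disc. Hence
$$e^\circ=-\mathrm{Res}\;Y^{-1}E^\circ(\mathcal P^\circ)^{-1}$$
has rank at most $2s(2t+1)$.

By taking $t$ large and then $M$ large, we make $\|\widehat K-K^\circ\|$ and $\|\mathcal P-\mathcal P^\circ\|$ as small as we wish. Then $\mathcal P$ has a uniformly bounded analytic inverse on $\Omega$. By (13),
$$(1-YU')^{-1}=E(\widehat K)\,\mathcal P(Y)^{-1}.$$
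The Riesz projector $e$ of $U'$ for $\Omega$ therefore has bounded norm. Fix $t$ so large that $\|e-e^\circ\|<1$ for all large $M$. Then $e^\circ$ is injective on the image of $e$, so $e$ has bounded rank.

### Step 4. The projector does not kill $x$

The vector $Jx$ is supported in degrees at least $j_0$, and $j_0-n\to\infty$. Proposition 7 gives $\widehat KJx=o(1)$ and $\widehat Kx=\alpha_1x+o(1)$. Put $a(Y)=\alpha_1^{-1}x-YJx$. Then
$$E(\widehat K)\,a=x-YJx+o(1),\qquad F(\widehat K)\,a=\alpha_1^{-1}x+o(1).$$
Since $J^2x=x$, (13) gives $\mathcal P(Y)a(Y)=\varphi(Y)x+o(1)$. The function $\varphi$ is bounded away from zero on $\Omega$. Therefore
$$(1-YU')^{-1}x=\frac{x-YJx}{\varphi(Y)}+o(1).$$
Take residues, using $Y_1\varphi'(Y_1)=-(1+Y_1^2)$. We get
$$ex=\frac{x-Y_1Jx}{1+Y_1^2}+o(1).$$
The vectors $x$ and $Jx$ have disjoint supports, and $|Y_1|=|Y_0|$. So $\|ex\|$ is bounded away from $0$.

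### Step 5. Conclusion

Apply Lemma 3 to the weights $n+1$ and $k'$. It gives a simultaneous eigenvector in $eH_{k'}$ with $T_\ell$-eigenvalues $a_\ell(g_1)+o(1)$, uniformly in $\ell$. Its $U_{k'}$-eigenvalue is $\alpha'=p^\kappa/Y$ for some $Y$ with $|Y-Y_0|<\tau$. Hence $|p^{-\kappa}\alpha'-\mu|<\eta$.

Finally, $v(\alpha')=\kappa+v(\mu)$ and $k'/\kappa\to\infty$. So $0<v(\alpha')<(k'-2)/2$ for large $M$. By classicality, the eigenvector comes from a newform $g'$ of level dividing $N'$ with small root $\alpha'$. For large $M$ it satisfies $d(g,g')<\eta$. ∎

## References

[AS] A. Ash, G. Stevens, *Cohomology of arithmetic groups and congruences between systems of Hecke eigenvalues*, J. reine angew. Math. 365 (1986); *Modular forms in characteristic ℓ and special values of their L-functions*, Duke Math. J. 53 (1986).

[BCKL] J. Bellaïche, G. Chenevier, C. Khare, M. Larsen, *Converging sequences of p-adic Galois representations and density theorems*, IMRN (2005).

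[BP] J. Bergdall, R. Pollack, *Slopes of modular forms and the ghost conjecture*, IMRN (2019).

[Bu] K. Buzzard, *Questions about slopes of modular forms*, Astérisque 298 (2005).

[Ca] H. Carayol, *Sur les représentations ℓ-adiques associées aux formes modulaires de Hilbert*, Ann. Sci. ÉNS 19 (1986).

[CE] F. Calegari, M. Emerton, *The Hecke algebra $\mathbf T_k$ has large index*, Math. Res. Lett. 11 (2004).

[KRW] I. Kiming, N. Rustom, G. Wiese, *On certain finiteness questions in the arithmetic of modular forms*, J. London Math. Soc. 94 (2016).

[LTXZ] R. Liu, N. X. Truong, L. Xiao, B. Zhao, *Slopes of modular forms and geometry of eigencurves*, arXiv:2302.07697.

[LW] J. Lang, P. Wake, *The Eisenstein ideal at prime-square level has constant rank*, arXiv:2501.04162.

[LWX] R. Liu, D. Wan, L. Xiao, *The eigencurve over the boundary of weight space*, Duke Math. J. 166 (2017).

[Se1] J.-P. Serre, *Endomorphismes complètement continus des espaces de Banach p-adiques*, Publ. Math. IHÉS 12 (1962).

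[Se2] J.-P. Serre, *Trees*, Springer, 1980.
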